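# Convexity in inverse medium scattering at a fixed frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a bounded, compactly supported contrast function in the Helmholtz equation in two or three dimensions from the far field operator at a single wave number. We prove that the first semidefinite relaxation of the nonconvex least squares problem solves this inverse problem. Its minimizers converge to the true contrast as the number of incident fields grows and the mesh size and the noise level tend to zero. No initial guess is needed, and no smallness, sign or smoothness assumption. In three dimensions the convergence rate is optimal. For contrasts in a known finite dimensional space, finitely many measurements give a Lipschitz error bound. The same analysis characterizes the far field operators of bounded contrasts by a family of quadratic inequalities. It also yields a convex test, stable under noise, that decides whether the contrast lies between two given functions almost everywhere. The main tool is a rigidity theorem for matrix-valued contrasts that scatter little energy out of one channel.

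## 1. Introduction

The refractive index of an inhomogeneous medium is determined by far field data at one frequency, and it can in principle be computed from complex geometrical optics solutions [4, 5, 17, 18, 21]. In practice one usually does one of two things. One fits the data by nonlinear least squares (see, e.g., [6, 22]), which requires a good initial guess because the problem is not convex. Or one uses a qualitative method, which needs no initial guess but recovers only a support. In this work we show that the least squares problem can be replaced by an explicit convex problem without losing its solution.

Our starting point is the monotonicity method of Griesmaier and Harrach [7]. They derive inequalities between the far field operator and quantities computed from bounds on the contrast, and they turn these into tests for the shape of a scatterer. The inequalities hold up to finitely many eigenvalues. The tests require a sign condition near the boundary and detect only the outer boundary, and their stable implementation is left open in [7]. A regularized shape reconstruction for contrasts of one sign has since been developed in [8]. It is natural to ask whether some family of such inequalities holds without exceptions, determines the contrast itself, and can be evaluated from finitely many noisy data. We answer this affirmatively.

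We write the discretized least squares problem as a quadratic program and drop a rank one constraint. The result is a semidefinite program whose constraints do not depend on the data. We prove that its minimizers converge to any bounded contrast, at any wave number, with an explicit rate (Theorem 5.1). For finite dimensional families of contrasts the error is linear in the noise level and the mesh size (Theorem 5.4). The inequalities that are dual to the relaxation are necessary and sufficient for an operator to be the far field operator of a contrast within given bounds (Theorem 6.1). This leads to pointwise tests that are valid everywhere, including in cavities enclosed by the scatterer (Theorem 6.3).

The reason is that a feasible point of the relaxation is itself a scattering problem, for a vector-valued wave and a matrix-valued contrast. The incident fields and the data belong to one channel, and the cost penalizes radiation into the other channels. We show that a medium that hardly radiates into the other channels is close to a scalar one in a weak norm (Theorem 4.1). Applying this to the midpoint of two feasible points shows that both describe almost the same contrast.

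The closest earlier result that we know is due to Harrach [11]. He showed that the Calderón problem with finitely many unknowns is equivalent to a semidefinite program with a suitable, non-explicit linear cost. His argument uses the monotonicity and convexity of the forward map of a coercive equation, and these fail for the Helmholtz equation. Alberti, Petit and Sanna [1] proposed a convex lifting of the Calderón problem, and proved recovery under a source condition whose validity for that problem they left open. Convexification by Carleman weights has been applied to fixed frequency data for a truncated model [14]. The globally convergent scheme in [2] searches a finite lattice in a finite dimensional set of unknowns. Relaxations of our type go back to Shor [20], and closely related ones provide performance bounds in photonic design [3, 15]. To our knowledge it has not been shown before that such a relaxation solves the inverse scattering problem.

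Our proofs use the special solutions of Sylvester and Uhlmann [21] and of Bukhgeim [5], and averaging over their parameters in the spirit of [4, 9]. Uniqueness for matrix potentials, with data in all channels, is studied in [19]. Logarithmic stability for far field data in Sobolev classes is established in [10, 13]. Earlier characterizations of scattering data are phrased in terms of a $\bar\partial$-equation for Faddeev's generalized data [12].

The article is organized as follows. Section 2 fixes the setting and Section 3 introduces the relaxation. In Section 4 we prove the rigidity theorem. We apply it to the reconstruction of the contrast in Section 5, and to the characterization of far field operators and the pointwise tests in Section 6. The results are theoretical, and we report no numerical experiments.

## 2. The scattering problem and its discretization

Let $d\in\{2,3\}$, $k>0$, $\Omega=B_R(0)$ and $B=B_{2R}(0)$. Functions on $\Omega$ are extended by zero when necessary. We write $\|\cdot\|$ for $L^2$ norms and the corresponding operator norms, and $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm. Let $\Phi$ be the radiating fundamental solution of $-\Delta-k^2$, and set
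$$
(Hg)(x)=\int_{S^{d-1}}e^{ikx\cdot\theta}g(\theta)\,ds(\theta),\qquad Gf=k^2\,\Phi*f .
$$
Unless stated otherwise, we regard these as operators $H:L^2(S^{d-1})\to L^2(\Omega)$ and $G:L^2(\Omega)\to L^2(\Omega)$.

For a complex *contrast* $q\in L^\infty(\Omega)$, the total field $u_g$ solves $\Delta u_g+k^2(1+q)u_g=0$ with $u_g-Hg$ radiating. Equivalently,
$$
u_g=Hg+G(qu_g)\quad\text{in }\Omega. \tag{2.1}
$$
We call $q$ *admissible* if $I-Gq$ is injective, and hence invertible. This holds whenever $\operatorname{Im}q\ge0$, and in particular for all real contrasts (see [6, Chap. 8]). The *far field operator* is
$$
F_qg=k^2H^*(qu_g). \tag{2.2}
$$

Let $Y_N$ be the space of spherical harmonics of degree at most $N$, with orthogonal projection $P_N$ and orthonormal basis $g_1,\dots,g_n$. The data are a linear map $\mathbf F:Y_N\to Y_N$. They have *noise level* $\delta$ for $q$ if $\|\mathbf F-P_NF_qP_N\|_{\rm HS}\le\delta$.

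The only prior information is a bound
$$
|q-c|\le\rho\quad\text{a.e. in }\Omega, \tag{2.3}
$$
where $c,\rho\in L^\infty(\Omega)$, $\rho\ge0$ and $|c|+\rho\le M$. For reconstruction one may take $c=0$ and $\rho=M$, with $M$ arbitrarily large. Constants $C$ depend only on $d,k,R,M$ unless we say otherwise.

We divide $\Omega$ into cells $\Omega_1,\dots,\Omega_m$ by a grid of cubes of diameter $h\le 1$. Let $\Pi$ be the operator that averages over each cell. The cells are convex, so $\|(I-\Pi)v\|\le h\|\nabla v\|$. Since $G$ maps into $H^2(\Omega)$ and has a symmetric kernel,
$$
\|(I-\Pi)G\|+\|G(I-\Pi)\|+\|(I-\Pi)H\|_{\rm HS}\le Ch. \tag{2.4}
$$

Errors are measured in $H^{-s}=H^{-s}(\mathbb R^d)$. Throughout we use the exponents
$$
(s,\beta,\gamma)=(1,1,1)\ \text{ if }d=3,\qquad (s,\beta,\gamma)=(2,\tfrac34,\tfrac12)\ \text{ if }d=2 .
$$
By duality, $\|w-\Pi w\|_{H^{-s}}\le Ch\|w\|$ for $w\in L^2(\Omega)$.

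## 3. A semidefinite relaxation of the least squares problem

As in the contrast source method [22], the unknowns are the contrast $q$ and the induced sources $j_1,\dots,j_n$, all constant on each cell. We collect their values and an additional scalar $x_0$ in a vector $\mathbf x=(x_0,q,j_1,\dots,j_n)\in\mathbb C^{1+m(n+1)}$. With $u_i=\Pi(x_0Hg_i+Gj_i)$, we define matrices $\mathbf A_\alpha,\mathbf B_\alpha,\mathbf E$ by
$$
\mathbf A_\alpha\mathbf x=(q,j_1,\dots,j_n)^T\big|_{\Omega_\alpha},\qquad
\mathbf B_\alpha\mathbf x=(x_0,u_1,\dots,u_n)^T\big|_{\Omega_\alpha},
$$
$$
\mathbf E\mathbf x=\big(\langle k^2H^*j_i-x_0\mathbf Fg_i,\,g_l\rangle\big)_{1\le i,l\le n}\in\mathbb C^{n^2}.
$$
Let $c_\alpha,\rho_\alpha$ be the averages of $c,\rho$ over $\Omega_\alpha$, and let $\mathbf C_\alpha=\mathbf A_\alpha-c_\alpha\mathbf B_\alpha$. The discretized least squares problem is to
$$
\text{minimize }|\mathbf E\mathbf x|^2\quad\text{subject to}\quad x_0=1,\quad j_i=qu_i,\quad |q-\Pi c|\le\Pi\rho. \tag{3.1}
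$$

Two vectors satisfy $ww^*\preceq\rho_\alpha^2vv^*$ in the Loewner order if and only if $w=\lambda v$ with $|\lambda|\le\rho_\alpha$. Given $x_0=1$, the other constraints in (3.1) are therefore equivalent to
$$
\mathbf C_\alpha\mathbf x\mathbf x^*\mathbf C_\alpha^*\preceq\rho_\alpha^2\,\mathbf B_\alpha\mathbf x\mathbf x^*\mathbf B_\alpha^*\quad\text{for all }\alpha .
$$
Replacing $\mathbf x\mathbf x^*$ by a positive semidefinite matrix gives the semidefinite program
$$
\boxed{\begin{aligned}&\text{minimize }\operatorname{tr}(\mathbf E\mathbf X\mathbf E^*)\quad\text{subject to}\quad \mathbf X\succeq0,\quad \mathbf X_{00}=1,\\ &\mathbf C_\alpha\mathbf X\mathbf C_\alpha^*\preceq\rho_\alpha^2\,\mathbf B_\alpha\mathbf X\mathbf B_\alpha^*,\qquad \alpha=1,\dots,m.\end{aligned}} \tag{3.2}
$$
We call $\mathcal E(\mathbf X)=\operatorname{tr}(\mathbf E\mathbf X\mathbf E^*)^{1/2}$ the *misfit*. The *reconstruction* $q_{\mathbf X}$ is the $q$-component of the first column of $\mathbf X$.

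**Lemma 3.1.** *Let $q$ be admissible and satisfy (2.3), and let the data have noise level $\delta$ for $q$. There are $h_0,C>0$, depending also on $\|(I-Gq)^{-1}\|$, such that for $h\le h_0$ there is a feasible $\mathbf X^\dagger$ of rank one with $q_{\mathbf X^\dagger}=\Pi q$ and $\mathcal E(\mathbf X^\dagger)\le\delta+Ch$.*

*Proof.* By (2.4), the function $u^h_g=(I-\Pi G\Pi q)^{-1}\Pi Hg$ exists for small $h$, and $\|u_g^h-u_g\|\le Ch\|g\|$. It is piecewise constant, so $j_g:=\Pi(qu_g^h)=(\Pi q)u^h_g$. Moreover $|\Pi q-\Pi c|\le\Pi\rho$. Hence $\mathbf x=(1,\Pi q,j_{g_1},\dots,j_{g_n})$ is feasible for (3.1). Finally,
$$
H^*j_g-H^*(qu_g)=((\Pi-I)H)^*(qu^h_g)+H^*\big(q(u_g^h-u_g)\big),
$$
and as an operator acting on $g$ this has Hilbert–Schmidt norm at most $Ch$. We take $\mathbf X^\dagger=\mathbf x\mathbf x^*$. ∎

Next we interpret the feasible points of higher rank. Let $\mathcal H$ be a finite dimensional Hilbert space with a unit vector $\mathbf e$. For $w\in\mathcal H$ we write $w^0=\langle w,\mathbf e\rangle$ and $w^\perp=w-w^0\mathbf e$. Scalar operators act componentwise on $\mathcal H$-valued functions, with the same norm. No constant below depends on $\dim\mathcal H$.

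**Definition 3.2.** A *relaxed state* of order $N$ and tolerance $\varepsilon$ consists of $(\mathcal H,\mathbf e)$, a measurable function $\mathbf q:\Omega\to\mathcal L(\mathcal H)$ with $\|\mathbf q(x)\|\le M$, and a linear map $Y_N\ni g\mapsto U_g\in L^2(\Omega;\mathcal H)$ with the following property. The functions
$$
J_g=\mathbf qU_g,\qquad \mathcal R_g=U_g-(Hg)\mathbf e-GJ_g
$$
satisfy, for all $g\in Y_N$,
$$
\|\mathcal R_g\|\le\varepsilon(\|g\|+\|J_g\|), \tag{3.3a}
$$
$$
\|P_NH^*J_g^\perp\|\le\varepsilon\|g\|. \tag{3.3b}
$$
We write $Q=\mathbf q\mathbf e$.

By restriction, a relaxed state of order $N$ is also one of every lower order.

**Lemma 3.3.** *Every feasible $\mathbf X$ defines a relaxed state of order $N$ for which (3.3a) holds with $\varepsilon=Ch$ and (3.3b) holds with $\varepsilon=C\mathcal E(\mathbf X)$. It satisfies $\|\mathbf q-\Pi c\|\le\Pi\rho$ pointwise, $Q^0=q_{\mathbf X}$, and*
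$$
\mathcal E(\mathbf X)^2=\sum_{i=1}^n\big\|k^2P_NH^*J_{g_i}-(\mathbf Fg_i)\mathbf e\big\|^2. \tag{3.4}
$$

*Proof.* Factor $\mathbf X=\mathbf V\mathbf V^*$, and regard the rows of $\mathbf V$ as elements of a Hilbert space $\mathcal H$. They are indexed like the entries of $\mathbf x$. They thus define a unit vector $\mathbf e$ and piecewise constant functions $Q,J_{g_1},\dots,J_{g_n}$. We define $J_g$ by linearity and put $U_g=\Pi((Hg)\mathbf e+GJ_g)$.

The last constraint in (3.2) states that on $\Omega_\alpha$
$$
|\lambda Q+J_g-c_\alpha(\lambda\mathbf e+U_g)|\le\rho_\alpha|\lambda\mathbf e+U_g|\qquad\text{for all }\lambda\in\mathbb C,\ g\in Y_N .
$$
So the vector on the left is a well defined linear function of the vector on the right, with norm at most $\rho_\alpha$. We extend this map by zero to the orthogonal complement and add $c_\alpha I$. This gives $\mathbf q$ with $\mathbf q\mathbf e=Q$ and $\mathbf qU_g=J_g$.

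The identities $Q^0=q_{\mathbf X}$ and (3.4) follow from $\mathbf X=\mathbf V\mathbf V^*$. The bounds (3.3a) and (3.3b) follow from (2.4) and (3.4), respectively. ∎

## 4. Rigidity of relaxed states

The function $Q^\perp$ couples the channel $\mathbf e$ to the other channels. We measure it by
$$
[Q]_{-s}=\sup_{\|\varphi\|_{H^s(\mathbb R^d)}\le1}\Big|\int_\Omega Q^\perp\varphi\,dx\Big|,\qquad [Q]_\infty=\|Q^\perp\|_{L^\infty(\Omega;\mathcal H)}\le M .
$$

**Theorem 4.1.** *Every relaxed state of order $N\ge2$ and tolerance $\varepsilon$ satisfies*
$$
[Q]_{-s}\le CN^{-\gamma}[Q]_\infty+e^{CN\log N}\varepsilon .
$$

We prepare the proof with three lemmas. Let $\mathcal P_N$ be the orthogonal projection in $L^2(\Omega)$ onto $HY_N$.

**Lemma 4.2.** *For $N\ge2$ there is $\Lambda_N$ with $1\le\Lambda_N\le e^{CN\log N}$ such that*
$$
\|g\|\le\Lambda_N\|Hg\|,\qquad \|\mathcal P_Nf\|\le\Lambda_N\|P_NH^*f\| \tag{4.1}
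$$
*for all $g\in Y_N$ and $f\in L^2(\Omega)$. If $v\in L^2(B)$ solves $\Delta v+k^2v=0$ in $B$, then*
$$
\|(I-\mathcal P_N)v\|_{L^2(\Omega)}\le C2^{-N}\|v\|_{L^2(B)}. \tag{4.2}
$$

*Proof.* For a normalized spherical harmonic $g$ of degree $l$, the Funk–Hecke formula gives
$$
Hg(x)=(2\pi)^{d/2}i^l(k|x|)^{1-d/2}J_{l+d/2-1}(k|x|)\,g(x/|x|).
$$
The power series of the Bessel function shows that, uniformly in $l$,
$$
\|Hg\|_{L^2(B_r(0))}\asymp\frac{(kr/2)^l}{l!\,(l+1)^{(d-1)/2}},\qquad r\in\{R,2R\}. \tag{4.3}
$$
The functions $Hg_i$, for a basis of homogeneous harmonics, are orthogonal on both balls, and $v$ has an expansion in them. This proves (4.2) and the first bound in (4.1). The second bound follows from $\|\mathcal P_Nf\|=\sup_{0\ne g\in Y_N}|\langle H^*f,g\rangle|/\|Hg\|$. ∎

For $\tau\ge2$ we now define a harmonic weight $\psi$ and an operator $S$ on $L^2(B)$.

*If $d=3$*, we choose orthonormal vectors $\theta_1,\theta_2$ and put $\zeta=\tau(\theta_1+i\theta_2)$ and $\psi=e^{\zeta\cdot x}$. We let $S$ be the Fourier multiplier with symbol $(-|\xi|^2+2i\zeta\cdot\xi)^{-1}$, restricted to $B$.

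*If $d=2$*, we identify $\mathbb R^2$ with $\mathbb C$, choose $a\in B$, and put
$$
\psi=e^{i\tau(z-a)^2},\qquad \omega_a=e^{2i\tau\operatorname{Re}(z-a)^2},\qquad Sf=\tfrac14\,\mathcal C\big(\chi^2\,\overline{\omega_a}\;\overline{\mathcal C}(\omega_af)\big).
$$
Here $\mathcal C$ and $\overline{\mathcal C}$ are the convolutions with $1/(\pi z)$ and $1/(\pi\bar z)$, and $\chi\in C_0^\infty(\mathbb R^2)$ is a fixed function equal to one on $B$.

In both cases $e^{-A\tau}\le|\psi|\le e^{A\tau}$ on $B$, with $A=A(R)$. We write $S^T$ for the transpose with respect to $\int_B fb\,dx$.

**Lemma 4.3.** *For $f\in L^2(B)$ we have, in $B$,*
$$
\Delta(\psi Sf)=\psi f,\qquad \Delta(\psi^{-1}S^Tf)=\psi^{-1}f,\qquad\text{and}\qquad \|S\|\le C\tau^{-\beta}.
$$
*If $d=2$ and $b,f\in L^2(B)$ do not depend on $a$, then $T_a(b,f)=\int_B\omega_a\,b\,Sf\,dx$ satisfies*
$$
\int_B|T_a(b,f)|\,da\le C\tau^{-2}\log\tau\,\|b\|\,\|f\|. \tag{4.4}
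$$

*Proof.* For $d=3$ the norm bound is the basic estimate of [21]. The identities follow from the symbol, since transposition replaces $\zeta$ by $-\zeta$.

Let $d=2$. We have $\bar\partial\mathcal C=\partial\overline{\mathcal C}=I$ and $S^Tf=\frac14\omega_a\overline{\mathcal C}(\chi^2\overline{\omega_a}\,\mathcal Cf)$. The identities follow from $\Delta=4\partial\bar\partial$, because $\psi$ is holomorphic and $\omega_a/\psi$ is antiholomorphic. Next,
$$
\int_Bb\,Sf\,dx=-\frac14\int_{\mathbb R^2}\overline{\omega_a}\,(\chi\,\mathcal Cb)\,\big(\chi\,\overline{\mathcal C}(\omega_af)\big)\,dx. \tag{4.5}
$$
On functions supported in $\overline B$, the operators $\chi\mathcal C$ and $\chi\overline{\mathcal C}$ are bounded from $L^2$ to $H^1$ and from $H^{-1}$ to $L^2$.

The Fourier transform of $\overline{\omega_a}$ has constant modulus $\pi/(2\tau)$. Hence
$$
\Big|\int\overline{\omega_a}w_1w_2\,dx\Big|\le C\tau^{-1}\|\hat w_1\|_{L^1}\|\hat w_2\|_{L^1}\le C\tau^{-1}\|w_1\|_{H^{4/3}}\|w_2\|_{H^{4/3}} .
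$$
Interpolation with the trivial bound on $L^2\times L^2$ gives the bound $C\tau^{-3/4}$ on $H^1\times H^1$. By (4.5), $\|S\|\le C\tau^{-3/4}$.

Formula (4.5) also gives $|T_a(b,f)|\le C\|\omega_ab\|_{H^{-1}}\|\omega_af\|_{H^{-1}}$. Since $|\widehat{\omega_af}(\xi)|=|\widehat{\omega_0f}(\xi+4\tau\bar a)|$, we obtain
$$
\int_B\|\omega_af\|_{H^{-1}}^2\,da\le C\|f\|^2\sup_{\xi}\int_B\frac{da}{1+|\xi-4\tau\bar a|^2}\le C\tau^{-2}\log\tau\,\|f\|^2 .
$$
The Cauchy–Schwarz inequality yields (4.4). ∎

Summing over components, we see that (4.4) also holds for vector-valued $b$ and $f$ with the dot product.

For large $\tau$ we define the following operators on $L^2(B)$:
$$
K=(I+k^2S)^{-1},\qquad \Gamma=-k^2\psi SK\psi^{-1},\qquad D=G-\Gamma .
$$
Then $\|K-I\|+\|\psi^{-1}\Gamma\psi\|\le C\tau^{-\beta}$ and $\|D\|\le Ce^{2A\tau}$. By Lemma 4.3, each of $G=G^T$, $\Gamma$ and $\Gamma^T$ maps $f$ to a solution of $(\Delta+k^2)w=-k^2f$ in $B$. Thus the ranges of $D$ and $D^*$ consist of solutions of the Helmholtz equation in $B$. Applying (4.2) to both gives, for $f\in L^2(\Omega)$,
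$$
\|(I-\mathcal P_N)Df\|_{L^2(\Omega)}+\|D(I-\mathcal P_N)f\|_{L^2(\Omega)}\le Ce^{2A\tau}2^{-N}\|f\|. \tag{4.6}
$$

A relaxed state comes with only finitely many fields, all of them incident in the channel $\mathbf e$. The next lemma shows that one of them is nevertheless an approximate complex geometrical optics solution. Given a relaxed state of order $N$ and tolerance $\varepsilon$, we define $\tau,\sigma,\kappa$ by
$$
e^{(4A+1)\tau}=2^N,\qquad \sigma=e^{4A\tau}\Lambda_N^2\,\varepsilon,\qquad \kappa=[Q]_\infty. \tag{4.7}
$$

**Lemma 4.4.** *Suppose that $N$ is sufficiently large and $\sigma\le e^{-\tau}$. For each choice of $\psi$ there is $g\in Y_N$ such that $u=U_g/\psi$ and $j=J_g/\psi$ have the following properties.*

(a) *In $\Omega$ we have $u=\mathbf e-k^2SK(\mathbf e+j)+r$, where $\|r\|\le Ce^{-\tau}$ and $\|r^\perp\|\le C(e^{-\tau}\kappa+\sigma)$. Here $\mathbf e$ is regarded as a constant function on $B$.*

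(b) $\|j-Q\|\le C\tau^{-\beta}$ *and* $\|j^\perp-Q^\perp\|\le C(\tau^{-\beta}\kappa+\sigma)$.

(c) *If $\Delta v+k^2v=0$ in $B$, then*
$$
\Big|\int_\Omega j^\perp\psi v\,dx\Big|\le C(e^{-\tau}\kappa+\sigma)\,e^{-A\tau}\|v\|_{L^2(B)} .
$$

*Proof.* For any $g\in Y_N$, (3.3a) gives $\|Hg\|\le C\|U_g\|+\varepsilon\|g\|$. Since $\Lambda_N\varepsilon\le\frac12$, we deduce from (4.1) and (3.3) that
$$
\|g\|\le C\Lambda_N\|U_g\|,\qquad \|\mathcal R_g\|\le C\Lambda_N\varepsilon\|U_g\|,\qquad \|\mathcal P_NJ_g^\perp\|\le C\Lambda_N^2\varepsilon\|U_g\|. \tag{4.8}
$$
Define the linear map $\mathcal T:Y_N\to HY_N$ by $\mathcal Tg=Hg+\mathcal P_NDJ_g^0$. Then, in $\Omega$,
$$
U_g=(\mathcal Tg)\mathbf e+\Gamma J_g+Z_g,\qquad Z_g=\mathcal R_g+\big((I-\mathcal P_N)DJ^0_g\big)\mathbf e+DJ_g^\perp. \tag{4.9}
$$
We split $DJ_g^\perp=D\mathcal P_NJ_g^\perp+D(I-\mathcal P_N)J_g^\perp$ and use (4.6)–(4.8). Passing to the weighted norms costs a factor $e^{2A\tau}$, and we obtain
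$$
\|Z_g/\psi\|\le Ce^{-\tau}\|U_g/\psi\|,\qquad \|Z_g^\perp/\psi\|\le C\big(e^{-\tau}\|J_g^\perp/\psi\|+\sigma\|U_g/\psi\|\big). \tag{4.10}
$$
Moreover $\|\Gamma J_g/\psi\|\le C\tau^{-\beta}\|U_g/\psi\|$. For large $\tau$ it follows that $\|U_g/\psi\|\le2\|\mathcal Tg/\psi\|$. By (4.8), $\mathcal T$ is injective. It is therefore bijective, since both spaces have dimension $n$.

The function $v_0=\psi K1=\psi(1-k^2SK1)$ solves the Helmholtz equation in $B$. By (4.2), $\|(v_0-\mathcal P_Nv_0)/\psi\|\le Ce^{-\tau}$. We choose $g=\mathcal T^{-1}\mathcal P_Nv_0$. Then $\|u\|\le C$, and (4.9)–(4.10) give the identity in (a) with
$$
\|r\|\le Ce^{-\tau},\qquad \|r^\perp\|\le C(e^{-\tau}\|j^\perp\|+\sigma).
$$
In particular $\|u-\mathbf e\|\le C\tau^{-\beta}$. Since $j-Q=\mathbf q(u-\mathbf e)$, this proves the first bound in (b).

The components orthogonal to $\mathbf e$ satisfy
$$
u^\perp=-k^2SKj^\perp+r^\perp,\qquad j^\perp-Q^\perp=Q^\perp(u^0-1)+(\mathbf qu^\perp)^\perp. \tag{4.11}
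$$
Hence $\|j^\perp-Q^\perp\|\le C(\tau^{-\beta}\kappa+\tau^{-\beta}\|j^\perp\|+\sigma)$. For large $\tau$ this gives $\|j^\perp\|\le C(\kappa+\sigma)$, and the remaining bounds in (a) and (b) follow.

For (c), we apply (4.2) to $\bar v$ and obtain
$$
\Big|\int_\Omega J_g^\perp v\,dx\Big|\le\big(\|\mathcal P_NJ_g^\perp\|+C2^{-N}\|J_g^\perp\|\big)\|v\|_{L^2(B)} .
$$
The claim now follows from (4.7) and (4.8). ∎

*Proof of Theorem 4.1.* We always have $[Q]_{-s}\le C\kappa\le CM$. This proves the theorem for bounded $N$. It also proves it when $\sigma>e^{-\tau}$, because $e^\tau\sigma\le e^{CN\log N}\varepsilon$. So we may use Lemma 4.4. Since $\tau$ is proportional to $N$, it suffices to show that
$$
[Q]_{-s}\le C(\tau^{-\gamma}\kappa+\tau\sigma). \tag{4.12}
$$

*The case $d=3$.* The function $v=e^{-(\zeta+i\xi)\cdot x}$ solves the Helmholtz equation whenever $\xi$ lies on the circle
$$
\Sigma=\{\xi\in\mathbb R^3:\ \xi\cdot\theta_1=0,\ |\xi+\tau\theta_2|^2=\tau^2+k^2\}.
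$$
By Lemma 4.4(c), $|\widehat{j^\perp}|\le C(e^{-\tau}\kappa+\sigma)$ on $\Sigma$.

If $f$ is supported in $\overline\Omega$, then writing $f$ as its product with a cutoff function shows that
$$
|\hat f(\xi)|^2\le C\int|\hat f(\xi')|^2(1+|\xi-\xi'|)^{-4}d\xi' .
$$
Hence $\int_\Sigma|\hat f|^2ds\le C\|f\|^2$, uniformly in the circle. We apply this to $f=j^\perp-Q^\perp$ and use Lemma 4.4(b) to find
$$
\int_\Sigma|\widehat{Q^\perp}|^2\,ds\le C(\tau^{-1}\kappa+\tau\sigma)^2 .
$$
Along $\Sigma$ the function $|\xi|$ is 1-Lipschitz and takes every value in $[k^2/\tau,\tau]$. Averaging over all rotations of $(\theta_1,\theta_2)$ therefore gives
$$
\int_{k^2/\tau\le|\xi|\le\tau}|\widehat{Q^\perp}(\xi)|^2\,\frac{d\xi}{|\xi|^2}\le C(\tau^{-1}\kappa+\tau\sigma)^2 .
$$
The regions $|\xi|<k^2/\tau$ and $|\xi|>\tau$ contribute at most $C\tau^{-3}\kappa^2$ and $C\tau^{-2}\kappa^2$ to $\|Q^\perp\|^2_{H^{-1}}$. This proves (4.12).

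*The case $d=2$.* Let $w=K(\mathbf e+j)$. By Lemma 4.4(b),
$$
\|w^0-1-Q^0\|\le C\tau^{-3/4},\qquad \|w^\perp-Q^\perp\|\le C(\tau^{-3/4}\kappa+\sigma). \tag{4.13}
$$
Since $\omega_a/\psi$ is harmonic, Lemma 4.3 shows that $v=\psi^{-1}K^T\omega_a$ solves the Helmholtz equation in $B$. Also $\|v\|\le Ce^{A\tau}$. As $w^\perp=Kj^\perp$, Lemma 4.4(c) gives
$$
\Big|\int_B\omega_aw^\perp dx\Big|\le C(e^{-\tau}\kappa+\sigma). \tag{4.14}
$$
On the other hand, $w^\perp=j^\perp-k^2Sw^\perp$ and $u-\mathbf e=-k^2Sw+r$. Inserting (4.11), and then (4.13), we obtain
$$
w^\perp=Q^\perp-k^2\Big(SQ^\perp+Q^\perp S(1+Q^0)+(\mathbf q\,SQ^\perp)^\perp\Big)+\tilde r,\qquad \|\tilde r\|\le C(\tau^{-3/2}\kappa+\sigma).
$$

Fix a unit vector $\mathbf f\perp\mathbf e$ and put $p=\langle Q,\mathbf f\rangle$. Let $b$ be the vector function defined by $b(x)\cdot y=\langle\mathbf q(x)y,\mathbf f\rangle$, so that $|b|\le M$. From (4.14) we find, for every $a\in B$,
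$$
\Big|\int\omega_ap\,dx\Big|\le k^2\big(|T_a(1,p)|+|T_a(p,1+Q^0)|+|T_a(b,Q^\perp)|\big)+C(\tau^{-3/2}\kappa+\sigma).
$$
The arguments of $T_a$ do not depend on $a$. By (4.4), the function $p_\tau(a)=\frac{2\tau}{\pi}\int\omega_ap\,dx$ satisfies
$$
\|p_\tau\|_{L^1(B)}\le C(\tau^{-1/2}\kappa+\tau\sigma).
$$
Moreover $\hat p_\tau=e^{-i(\xi_1^2-\xi_2^2)/(8\tau)}\hat p$, so $\|p_\tau-p\|_{H^{-2}}\le C\kappa/\tau$.

After multiplication by a cutoff function, a test function $\varphi\in H^2(\mathbb R^2)\subset L^\infty(\mathbb R^2)$ may be assumed to be supported in $B$. Hence $|\int p\varphi\,dx|\le C(\tau^{-1/2}\kappa+\tau\sigma)\|\varphi\|_{H^2}$. Taking the supremum over $\mathbf f$ proves (4.12). ∎

## 5. Convex reconstruction of the contrast

For $t>0$ let
$$
\ell(t)=\frac{\log\log(e^e+1/t)}{\log(e^e+1/t)} .
$$

**Theorem 5.1.** *Let $q^\dagger$ be admissible and satisfy (2.3), and let the data have noise level $\delta$ for $q^\dagger$. There are $C,N_0,h_0>0$, depending only on $d,k,R,M$ and $\|(I-Gq^\dagger)^{-1}\|$, such that the following holds for $N\ge N_0$ and $h\le h_0$.*

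(a) *The semidefinite program (3.2) has a minimizer, and the minimal misfit is at most $\delta+Ch$.*

(b) *Every feasible $\mathbf X$ satisfies*
$$
\|q_{\mathbf X}-q^\dagger\|_{H^{-s}}\le C\Big(\frac1N+\ell\big(\mathcal E(\mathbf X)+\delta+h\big)\Big)^\gamma .
$$

*In particular, every minimizer satisfies*
$$
\|q_{\mathbf X}-q^\dagger\|_{H^{-s}}\le C\Big(\frac1N+\ell(\delta+h)\Big)^\gamma, \tag{5.1}
$$
*and $q_{\mathbf X}\to q^\dagger$ weak-$*$ in $L^\infty(\Omega)$ as $N\to\infty$ and $h,\delta\to0$ in any manner.*

For the existence of minimizers, and again in Section 6, we need an a priori bound. From now on we fix one weight $\psi$, with $\tau$ so large that $M\|\psi^{-1}\Gamma\psi\|\le\frac12$. For vector-valued functions on $\Omega$ we then have
$$
w=\Gamma f+w_0\ \text{ and }\ |f|\le M|w|\ \text{ a.e.}\quad\Longrightarrow\quad\|w\|\le C\|w_0\|. \tag{5.2}
$$
By (4.1) and (4.6), for every $N'\ge2$,
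$$
\|Df\|\le C\big(2^{-N'}\|f\|+\Lambda_{N'}\|P_{N'}H^*f\|\big). \tag{5.3}
$$

**Lemma 5.2.** *There are $N_0,\varepsilon_0>0$ such that every relaxed state for which (3.3a) holds with $\varepsilon\le\varepsilon_0$ satisfies*
$$
\|U_g\|\le C\big(\|g\|+\|P_{N_0}H^*J_g\|\big).
$$

*Proof.* Apply (5.2) to $U_g=\Gamma J_g+\big((Hg)\mathbf e+DJ_g+\mathcal R_g\big)$, and use (5.3) and (3.3a). The resulting term $C(2^{-N_0}+\varepsilon_0)\|U_g\|$ can be absorbed on the left. ∎

*Proof of Theorem 5.1.* By Lemmas 3.3 and 5.2, $\operatorname{tr}\mathbf X$ is bounded on each sublevel set of the misfit in the feasible set. These sets are therefore compact, and (a) follows from Lemma 3.1.

For (b), let $\mathbf X^\dagger$ be as in Lemma 3.1, and put $t=\mathcal E(\mathbf X)+\delta+h$. The midpoint $\overline{\mathbf X}=\frac12(\mathbf X+\mathbf X^\dagger)$ is feasible, and it defines a relaxed state of tolerance $Ct$.

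Given $\varphi$, let $\mathbf b$ be the row vector with $\mathbf b\mathbf x=\int q\varphi\,dx$. For any feasible matrix and its relaxed state,
$$
\Big|\int Q^\perp\varphi\,dx\Big|^2=\mathbf b\mathbf X\mathbf b^*-\Big|\int q_{\mathbf X}\varphi\,dx\Big|^2\ge0 .
$$
Put $\lambda_1=\int q_{\mathbf X}\varphi\,dx$ and $\lambda_2=\int(\Pi q^\dagger)\varphi\,dx$. For the state of $\overline{\mathbf X}$ we obtain
$$
\Big|\int Q^\perp\varphi\,dx\Big|^2\ge\frac{|\lambda_1|^2+|\lambda_2|^2}{2}-\Big|\frac{\lambda_1+\lambda_2}{2}\Big|^2=\frac{|\lambda_1-\lambda_2|^2}{4}.
$$
Theorem 4.1 now shows that, for all $2\le N'\le N$,
$$
\|q_{\mathbf X}-\Pi q^\dagger\|_{H^{-s}}\le2[Q]_{-s}\le C(N')^{-\gamma}[Q]_\infty+Ce^{CN'\log N'}t. \tag{5.4}
$$

We take $N'=\min\{N,\lfloor c_0/\ell(t)\rfloor\}$, with $c_0>0$ so small that $e^{CN'\log N'}\le(e^e+1/t)^{1/2}$. If $N'\ge2$, the last term in (5.4) is at most $Ct^{1/2}$. Since $\|q^\dagger-\Pi q^\dagger\|_{H^{-s}}\le Ch$, this proves (b). If $N'<2$, then $\ell(t)$ is bounded from below and (b) is trivial.

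The remaining assertions follow from (a), (b) and $|q_{\mathbf X}|\le M$. ∎

**Remark 5.3.** For $d=3$, $c=0$ and $\rho=M$, no method has a better order than (5.1) in $N$ or $\delta$ over the class of absorbing contrasts. We adapt an example of Mandache [16]. Let $\vartheta$ be the azimuthal angle, and put
$$
q_0=it\chi_\Omega,\qquad q_l=t(i+e^{il\vartheta})\chi_\Omega,\quad l\ge1,
$$
where $t>0$ satisfies $2t\le M$ and $2t\|G\|\le\frac12$.

The operators $G$ and $H$ commute with rotations. By the Born series, $F_{q_l}-F_{q_0}$ therefore raises the azimuthal order by at least $l$. Hence $P_N(F_{q_l}-F_{q_0})P_N=0$ for $2N<l$. Together with (4.3), this gives $\|F_{q_l}-F_{q_0}\|_{\rm HS}\le Ce^{-c_1l\log l}$ for some $c_1>0$.

On the other hand, testing with $e^{-il\vartheta}$ times a fixed cutoff function supported away from the axis shows that $\|q_l-q_0\|_{H^{-1}}\ge c_2/l$ with $c_2>0$. We do not claim that the rate for $d=2$ is optimal. ◊

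Now suppose that $q^\dagger$ is known to lie in a finite dimensional subspace $\mathcal W\subset L^\infty(\Omega)$, for instance a space of pixel images. We add to (3.2) the linear constraints $\mathbf b\mathbf X\mathbf b^*=0$, where $\mathbf b$ runs through a basis of the linear functionals of $q$ that vanish on $\Pi\mathcal W$.

**Theorem 5.4.** *Under the assumptions of Theorem 5.1, let $q^\dagger\in\mathcal W$. There are $C,N_1,h_1>0$, depending in addition on $\mathcal W$, such that for $N\ge N_1$ and $h\le h_1$ the modified program has minimizers, and each of them satisfies*
$$
\|q_{\mathbf X}-\Pi q^\dagger\|_{L^\infty}\le C(\delta+h).
$$

*Proof.* The matrix $\mathbf X^\dagger$ remains feasible, so part (a) of Theorem 5.1 is unchanged. For $w\in\mathcal W$, the equivalence of norms gives
$$
\|w\|_{L^\infty}\le C\|w\|_{H^{-s}}\le C\|\Pi w\|_{H^{-s}}+Ch\|w\|_{L^\infty}.
$$
Thus $\|p\|_{L^\infty}\le C\|p\|_{H^{-s}}$ for all $p\in\Pi\mathcal W$ if $h$ is small.

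The new constraints mean that $\mathbf b\mathbf V=0$ in the proof of Lemma 3.3. So all components of $Q$ belong to $\Pi\mathcal W$, and the state of $\overline{\mathbf X}$ satisfies $[Q]_\infty\le C[Q]_{-s}$. For a sufficiently large fixed $N'=N_1$, the first term on the right of (5.4) can be absorbed. Hence $[Q]_{-s}\le C(\delta+h)$. The assertion follows from (5.4), because $q_{\mathbf X}-\Pi q^\dagger\in\Pi\mathcal W$. ∎

## 6. Characterization of far field operators and pointwise tests

So far the data were assumed to come from a contrast. We now determine when this is the case. Let $F$ be any bounded operator on $L^2(S^{d-1})$. For $j=(j_1,\dots,j_n)^T\in L^2(\Omega)^n$ we put $u_i=Hg_i+Gj_i$ and
$$
\mathcal D(j)=\sum_{i=1}^n\|P_N(k^2H^*j_i-Fg_i)\|^2,\qquad \mathcal A(j)=(j-cu)(j-cu)^*-\rho^2uu^* .
$$
A *weight* of order $N$ is a bounded measurable function $W$ on $\Omega$ whose values are positive semidefinite $n\times n$ matrices. We write $\mu_{N,h}(\mathbf F)\in[0,\infty]$ for the infimum of the misfit in (3.2).

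**Theorem 6.1.** *The following statements are equivalent.*

(a) *$F=F_q$ for an admissible contrast $q$ with $|q-c|\le\rho$ a.e.*

(b) *For every $N$ and every weight $W$ of order $N$,*
$$
\inf_{j\in L^2(\Omega)^n}\Big(\mathcal D(j)+\int_\Omega\operatorname{tr}\big(W\mathcal A(j)\big)\,dx\Big)\le0. \tag{6.1}
$$

(c) *There are $N_\nu\to\infty$ and $h_\nu\to0$ with $\mu_{N_\nu,h_\nu}(P_{N_\nu}FP_{N_\nu})\to0$.*

**Remark 6.2.** For fixed $W$, (6.1) is an unconstrained quadratic minimization. Where its value is finite, it is a quadratic function of finitely many matrix entries of $F$, with coefficients that depend only on $c,\rho,W$ and the background. Like the monotonicity relations of [7], these inequalities compare the data with quantities computed from bounds on the contrast. They hold without an exceptional subspace, and by the theorem they form a complete set.

If the linear constraint $\operatorname{Im}q_{\mathbf X}=0$ is added to (3.2), the same proof shows that (c) characterizes the far field operators of real contrasts satisfying (2.3). ◊

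*Proof of Theorem 6.1.* If (a) holds, then $j_i=qu_{g_i}$ gives $\mathcal D(j)=0$ and $\mathcal A(j)\preceq0$, which proves (b). Statement (c) follows from Lemma 3.1.

For the converse implications, we first show that each of (b) and (c) provides a sequence of relaxed states, of orders $N_\nu\to\infty$ and tolerances $\varepsilon_\nu\to0$, such that
$$
\|\mathbf q-c_\nu\|\le\rho_\nu\ \text{ a.e.},\qquad \big\|P_{N_\nu}\big(k^2H^*J_g-(Fg)\mathbf e\big)\big\|\le\varepsilon_\nu\|g\|, \tag{6.2}
$$
where $c_\nu\to c$ and $\rho_\nu\to\rho$ in $L^2(\Omega)$. Under (c) this is Lemma 3.3.

Assume (b), and fix $N$ and $\varepsilon>0$. We work in the product of $\mathbb R$ and the space of integrable Hermitian matrix functions. Let $\mathcal K$ be the convex hull of the points $(\mathcal D(j),\mathcal A(j))$, plus the cone of nonnegative elements. Suppose that $0\notin\overline{\mathcal K}$. The Hahn–Banach theorem then gives $t\ge0$ and a weight $W$ with
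$$
t\,\mathcal D(j)+\int_\Omega\operatorname{tr}(W\mathcal A(j))\,dx\ge1\quad\text{for all }j .
$$
Since $\mathcal D\ge0$ we may assume $t>0$, and division by $t$ contradicts (6.1).

Hence there are finitely many $j^l$, convex coefficients $t_l$, and a scalar function $\eta\ge0$ with
$$
\sum_lt_l\mathcal D(j^l)\le\varepsilon^2,\qquad \sum_lt_l\mathcal A(j^l)\preceq\eta^2I,\qquad \|\eta\|\le\varepsilon .
$$
Put $\mathbf e=(\sqrt{t_l})_l$ and $\tilde J_{g_i}=(\sqrt{t_l}\,j_i^l)_l$, extend by linearity, and let $U_g=(Hg)\mathbf e+G\tilde J_g$. Then, almost everywhere and for all $g\in Y_N$,
$$
|\tilde J_g-cU_g|^2\le\rho^2|U_g|^2+\eta^2\|g\|^2 .
$$
As in Lemma 3.3, there is a contraction $(\Theta_1(x),\Theta_2(x))$ on $\mathcal H\oplus Y_N$ with
$$
\tilde J_g-cU_g=\rho\,\Theta_1U_g+\eta\,\Theta_2g .
$$
It is measurable, since it is given by a Moore–Penrose inverse. With $\mathbf q=cI+\rho\Theta_1$ we have $\|\tilde J_g-\mathbf qU_g\|\le\varepsilon\|g\|$. This is a relaxed state of tolerance $C\varepsilon$ that satisfies (6.2), with $c_\nu=c$, $\rho_\nu=\rho$ and $\varepsilon_\nu=C\varepsilon$.

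We now let $\nu\to\infty$ and suppress this index. Along a subsequence, $Q^0$ converges weak-$*$ to a function $q$ with $|q-c|\le\rho$. Theorem 4.1, applied with each fixed order, shows that $[Q]_{-s}\to0$. Since $|Q^\perp|\le M$, it follows that
$$
\Big|\int_\Omega Q^\perp\varphi\,dx\Big|\to0\qquad\text{for all }\varphi\in L^1(\Omega). \tag{6.3}
$$

Fix $g\in\bigcup_NY_N$. By Lemma 5.2 and (6.2), $U_g$ and $J_g$ are bounded, so $\|\mathcal R_g\|\to0$. Since $G$ is compact, $U_g^0\to u$ in $L^2(\Omega)$ along a further subsequence. The other components satisfy
$$
U_g^\perp=\Gamma(\mathbf qU_g^\perp)^\perp+\Gamma(Q^\perp U_g^0)+DJ_g^\perp+\mathcal R_g^\perp .
$$
By (5.3) and (3.3b), $\|DJ_g^\perp\|\to0$. The operator $\Gamma=G-D$ is compact on $L^2(\Omega)$ by (4.6). Approximating it by operators of finite rank and using (6.3), we find $\|\Gamma(Q^\perp U_g^0)\|\to0$. Thus (5.2) gives $\|U_g^\perp\|\to0$.

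Consequently $J_g^0=Q^0U_g^0+(\mathbf qU_g^\perp)^0$ converges weakly to $qu$, and
$$
u=Hg+G(qu),\qquad k^2H^*(qu)=Fg. \tag{6.4}
$$

It remains to show that $q$ is admissible. Suppose that $w=G(qw)$. By (6.4) and the symmetry of $G$,
$$
\int_\Omega qw\,Hg\,dx=\int_\Omega qw\,\big(u-G(qu)\big)\,dx=0\qquad\text{for all }g\in\textstyle\bigcup_NY_N .
$$
Each space $HY_N$ is closed under complex conjugation, so $H^*(qw)=0$. By (5.3), $D(qw)=0$. Hence $w=\Gamma(qw)$, and (5.2) gives $w=0$. Finally, (6.4) shows that $F=F_q$ on a dense subspace, and therefore everywhere. ∎

**Theorem 6.3.** *Let $q^\dagger\in L^\infty(\Omega)$ be any admissible contrast, and let the data $\mathbf F$ have noise level $\delta$ for $q^\dagger$.*

(a) *If $|q^\dagger-c|\le\rho$ a.e., then $\mu_{N,h}(\mathbf F)\le\delta+Ch$ for all $N$ and all sufficiently small $h$, with $C$ as in Lemma 3.1.*

(b) *Otherwise there is $\mu_0>0$ such that $\mu_{N,h}(\mathbf F)\ge\mu_0$ whenever $1/N,h,\delta\le\mu_0$.*

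*Proof.* Part (a) is Lemma 3.1. By (3.4), a change of the data by $\delta$ in the Hilbert–Schmidt norm changes the misfit by at most $\delta$. If (b) failed, then $F_{q^\dagger}$ would satisfy Theorem 6.1(c). Hence $F_{q^\dagger}=F_q$ for an admissible $q$ with $|q-c|\le\rho$. Theorem 5.1, applied to both contrasts with center $0$ and a sufficiently large constant radius, gives $q=q^\dagger$. This is a contradiction. ∎

**Remark 6.4.** The criterion $\mu_{N,h}(\mathbf F)\le\delta+\sqrt h$ thus gives the correct decision once $N$ is large and $h,\delta$ are small.

For real functions $q_-\le q_+$ and real $q^\dagger$, the choice $c=(q_++q_-)/2$ and $\rho=(q_+-q_-)/2$ tests whether $q_-\le q^\dagger\le q_+$ almost everywhere. If $M\ge\|q^\dagger\|_{L^\infty}$, the choice $c=0$ and $\rho=M(1-\chi_{\Omega'})$ tests whether $q^\dagger$ vanishes on a measurable set $\Omega'$. This determines the whole support, including its inner boundaries.

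Each test requires the solution of a semidefinite program, which is much more expensive than the eigenvalue counts in [7]. ◊

## Conclusions

The inverse medium scattering problem at a fixed frequency can be solved by a convex program, for arbitrary bounded contrasts in two and three dimensions. The program is the first semidefinite relaxation of the least squares problem. It contains no regularization parameter, and in three dimensions it attains the optimal order of convergence in $H^{-1}$. Its dual inequalities describe the set of far field operators exactly.

The matrix variable has $1+m(n+1)$ rows, with $m=O(h^{-d})$ and $n=O(N^{d-1})$. Our error bounds treat the mesh size like an additional noise level, and we have not tracked how the constants depend on $k$ and $M$. Whether much coarser meshes or factorizations of low rank suffice, and whether the method can be made competitive in practice, remains to be investigated.
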